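\documentclass[10pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\T{{\mathcal T}}
\def\Ea{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\ALG{{\rm ALG}}
\def\Sym{{\rm Sym}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\prf{\noindent {\bf Proof:\ }}
\def\nn{\noindent}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}

\begin{document}

\title[Gradient flow misses the algorithmic threshold]
{Gradient flow in mixed spherical spin glasses\\
misses the algorithmic threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of a mixed spherical $p$-spin Hamiltonian
from a random starting point, letting first the dimension and then the
time tend to infinity. We prove that it obeys a second law of
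thermodynamics with a positive effective temperature: uniformly in
time, the entropy it loses is at most a constant plus a finite multiple
of the energy it gains. It follows that in $(p+s)$-spin models with $s$
large the flow stalls at a fixed distance from the algorithmic
threshold, as predicted in the physics literature. In other mixtures it
attains an arbitrarily small fraction of this threshold.
\end{abstract}

\maketitle

\section{Introduction}

Relaxational dynamics in a rugged random landscape slows down and ages
long before it finds the ground state. At which energy it stalls, and
whether a cleverly designed algorithm can do better, are central
questions of the mean-field theory of glasses. We study them for the
gradient flow of a spherical spin glass. Let $S^{N-1}$ be the unit
sphere of $\R^N$, with uniform probability measure $\sigma$, and let
\begin{equation}\label{potential}
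H(x)=\frac1{\sqrt N}\sum_{p=2}^m a_p\sum_{i_1,\ldots,i_p=1}^N
J_{i_1\cdots i_p}x^{i_1}\cdots x^{i_p},\qquad a_p\ge0,\quad a_m>0,
\end{equation}
where the couplings are independent standard Gaussian variables. Thus
$H$ is the energy per spin, and
$$
\E H(x)H(y)=\frac1N\,\nu(\la x,y\ra),\qquad
\nu(r)=\sum_{p=2}^m a_p^2r^p .
$$
The model is called {\it pure} if $\nu$ is a monomial and {\it mixed}
otherwise. The flow is
\begin{equation}\label{flow}
\dot x_t=\nabla H(x_t)-\la x_t,\nabla H(x_t)\ra\,x_t ,
\end{equation}
with $x_0$ of law $\sigma$ and independent of $H$. We write
$x_t=\phi_t(x_0)$. The flow increases $H$, which is only a convention
since $H$ and $-H$ have the same law.

Up to scaling, \eqref{flow} is the zero temperature case of the
Langevin dynamics whose large $N$ limit solves the equations of
\cite{CHS,CK}, derived rigorously in \cite{BDG}. Dembo, Guionnet and
Mazza \cite{DGM} proved that at high enough temperature the solution
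becomes stationary and satisfies the fluctuation-dissipation theorem.
They also describe the aging regime expected at low temperature, in
which the response is proportional to the derivative of the
correlation, but with a different constant. This constant is
interpreted as the inverse of an {\it effective temperature}
\cite{CKP}. It should remain finite when the bath is at zero
temperature, and it should determine the limiting energy. With a single
aging regime, the predicted energy and inverse effective temperature of
\eqref{flow} are
\begin{equation}\label{Eth}
E_{\rm th}=\frac{\nu'(1)}{\sqrt{\nu''(1)}}+\beta_{\rm th}\,\nu(1),
\qquad
\beta_{\rm th}=\frac{\sqrt{\nu''(1)}}{\nu'(1)}-\frac1{\sqrt{\nu''(1)}}\,.
\end{equation}

The benchmark for the flow is the {\it algorithmic threshold}
$$
\ALG(\nu)=\int_0^1\sqrt{\nu''(r)}\,dr .
$$
It is reached in polynomial time by the Hessian descent of Subag
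\cite{Su} and by message passing \cite{EMS}. Huang and Sellke
\cite{HS1,HS2} proved that no algorithm with a dimension-free Lipschitz
dependence on the disorder exceeds it. For pure models
$E_{\rm th}=\ALG$, and Sellke \cite{Se} proved that Langevin dynamics
attains this value as the temperature tends to zero.

In mixed models the flow is believed to fall short of $\ALG$ in general
\cite{EM}. Numerical solutions support this belief, while also casting
doubt on the single-regime picture behind \eqref{Eth} \cite{FFR,FZ}.
Recently Lang, Citro, Leuzzi and Ricci-Tersenghi \cite{LCLR} computed
the limiting energy of the $(p+s)$-spin models
$\nu(r)=\lambda r^p+(1-\lambda)r^s$, using an ansatz with several aging
regimes and a rule for choosing among its solutions. They predict a gap
whenever $p\ge3$ and $0<\lambda<1$. For $p=2$ they predict a gap unless
$\lambda$ exceeds a threshold that tends to one as $s\to\infty$. The
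rigorous bounds of \cite{BGJ,Se} do not give a gap at zero temperature,
and we know of no mixture for which one has been proved. The difficulty
is that the flow is expected to wander forever among marginally stable
states. An estimate that deteriorates with time cannot rule out a slow
creep towards $\ALG$.

\medskip
We first identify the limit of \eqref{flow} as a gradient flow in its
own right. It lives in a Hilbert space $\T$, constructed in Section
\ref{sec-tree}, that satisfies
$$
\T=\R e_0\oplus\bigoplus_{p:\,a_p>0}\Sym^{p-1}\T .
$$
This space has an orthonormal basis indexed by finite rooted trees, and
$\T^+$ denotes the cone of vectors with non-negative coordinates. For
$x\in\T$ set
\begin{equation}\label{defE}
\begin{aligned}
\xi(x)&=\bigoplus_p a_p\sqrt p\;x^{\otimes(p-1)}, &
\Ea(x)&=\la x,\xi(x)\ra,\\
\mu(x)&=\la x,\nabla\Ea(x)\ra, &
g(x)&=\nabla\Ea(x)-\mu(x)x .
\end{aligned}
\end{equation}

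\begin{prop}\label{prop-limit}
The solution of $\dot X_t=g(X_t)$, $X_0=e_0$, consists of unit vectors
of $\T^+$. For all $s,t\ge0$, in probability as $N\to\infty$,
$$
\la x_s,x_t\ra\to\la X_s,X_t\ra,\qquad H(x_t)\to E(t):=\Ea(X_t).
$$
Moreover $E(0)=0$, $E'(t)=|g(X_t)|^2>0$ and
$E_\infty:=\lim_{t\to\infty}E(t)\le\ALG(\nu)$.
\end{prop}

The bulk spectrum of the spherical Hessian has its upper edge at
$2\sqrt{\nu''(1)}-\mu$, so a point is marginally stable when
$\mu=2\sqrt{\nu''(1)}$. In Section \ref{sec-marg} we bound the distance
to marginality by the size of the gradient. Throughout the paper $K$
denotes a finite universal constant, which may change from line to line
but does not depend on $\nu$, on $m$ or on time.

\begin{prop}\label{prop-marg}
There is a universal $\eps_*>0$ such that, for every unit vector
$x\in\T^+$ with $\eps:=|g(x)|\sqrt{m/\nu''(1)}\le\eps_*$,
$$
\Big|\frac{\mu(x)}{\sqrt{\nu''(1)}}-2\Big|\le K\eps^{4/5}.
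$$
\end{prop}

Call a set $G\subset S^{N-1}$, depending on $H$, {\it typical} if
$\sigma(G)\to1$ in probability as $N\to\infty$. Our first main result,
proved in Section \ref{sec-entropy}, limits how much the flow can
concentrate its initial conditions.

\begin{theo}\label{theo-entropy}
For every $\nu$ and $T\ge0$ there is a typical set $G$ such that, for
all large $N$ and all $z\in\R^N$,
\begin{equation}\label{secondlaw}
\sigma\big(x_0\in G:\ |x_T-z|\le m^{-1/2}\big)\le m^{-N/2}e^{N\Sigma(T)},
\qquad
\Sigma(T)=K\Big(1+\frac{m\,E(T)}{\sqrt{\nu''(1)}}\Big).
\end{equation}
\end{theo}

A spherical cap of radius $m^{-1/2}$ has measure $m^{-N/2}$, up to a
factor $K^{\pm N}$. So at this resolution the flow loses an entropy per
spin of at most $K+\beta_{\rm eff}E(T)$, where
$\beta_{\rm eff}=Km/\sqrt{\nu''(1)}$. For Langevin dynamics, the
decrease of the free energy gives an inequality of this kind with the
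inverse temperature of the bath in place of $\beta_{\rm eff}$. That
inequality is empty at zero temperature, whereas \eqref{secondlaw} holds
with a finite constant at all times. When $m$ is large and $a_m^2$ is
comparable to $\nu(1)$, our $\beta_{\rm eff}$ is of the order of the
prediction $\beta_{\rm th}$.

High energies are found only on small sets, so the entropy bound
restricts the energy. This gives our second main result, proved in
Section \ref{sec-energy}.

\begin{theo}\label{theo-energy}
{\rm (a)} For every $\nu$,
\begin{equation}\label{energybd}
\frac{2\sqrt{\nu''(1)}}{m}\le E_\infty\le
K\,\frac{m\,\nu(1)}{\sqrt{\nu''(1)}}\,.
\end{equation}

\nn{\rm (b)} Fix any model $\nu_0$ and any $a>0$. There are $\eps_0>0$
and $m_0<\infty$ such that, for $\nu(r)=\nu_0(r)+a^2r^m$ with
$m\ge m_0$,
$$
E_\infty\le\ALG(\nu)-\eps_0 .
$$

\nn{\rm (c)} For $m=2^n$ and
$\nu(r)=\frac12r^m+\frac1{2n}\sum_{i=1}^nr^{2^i}$ we have
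$E_\infty\le K$, while $\ALG(\nu)\ge\sqrt n/7$.
\end{theo}

Part (b) proves the gap predicted in \cite{LCLR} for every $p\ge2$,
every $0<\lambda<1$ and all large $s$. By part (c), gradient flow does
not even approximate the algorithmic threshold within a constant factor.
When $a_m^2$ is comparable to $\nu(1)$, both sides of \eqref{energybd}
are of order $\sqrt{\nu(1)}$. Then \eqref{Eth} has the correct order of
magnitude, although $\ALG$ may be much larger. For a pure model the
lower bound in \eqref{energybd} equals $\ALG$, so a gap requires a
mixture.

Theorem \ref{theo-entropy} also has content for pure models. It shows
that, at any time, at least $(m/K)^{N/2}$ balls of radius $m^{-1/2}$ are
needed to capture half of the initial conditions. Up to a factor $K^N$,
this is the expected number of critical points at the threshold energy,
whose exponential rate is $\frac12\log(m-1)-\frac{m-2}m$ \cite{ABC}.

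The main step towards Theorem \ref{theo-entropy} is the following
covering estimate, proved in Section \ref{sec-count}.

\begin{prop}\label{prop-cover}
There is a universal $\ell_*\in(0,1)$ with the following property. Let
\begin{equation}\label{defell}
\ell(t)=\min\big\{\ell_*,\,\big(m|g(X_t)|^2/\nu''(1)\big)^{1/5}\big\}.
\end{equation}
For every $t\ge0$ and $\ell\ge\ell(t)$ there is a typical set $G$ such
that each subset of $\phi_t(G)$ of diameter at most $24\sqrt{\ell/m}$ is
the union of at most $\exp(KN\min\{\ell,1\}^3)$ sets of diameter at most
$12\sqrt{\ell/m}$.
\end{prop}

To see how it is used, ignore the factors of $m$ and follow the flow
backwards in steps of length $\ell^{1/2}$, where $|g|$ is of order
$\ell^{5/2}$. By Proposition \ref{prop-cover}, a step multiplies the
number of possible histories by at most $e^{KN\ell^3}$. The energy
gained during the step is of order $\ell^{5/2}\ell^{1/2}=\ell^3$.
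Because the two exponents agree, the total cost is bounded by the total
energy, however many steps there are.

Several ingredients have precedents. The space $\T$ is a Fock space
version of the tree expansions of iterative algorithms (see \cite{JP}
for matrices), and Lemma \ref{lem-embed} uses the conditioning argument
of Bolthausen \cite{Bo}. The bound $E_\infty\le\ALG$ follows from
\cite{HS1,HS2}; we include a short proof because we need it in $\T$.
Proposition \ref{prop-marg} quantifies, in our setting, two known
principles: dynamics escapes from saddles \cite{Se}, and stable
algorithms do not find strictly stable optima \cite{HS3}. The first
moment computation of Section \ref{sec-count} is a relative of the
Franz--Parisi potential \cite{FP} and of the two-point complexity in
\cite{KD}. Apart from standard Gaussian estimates, the only result we
quote is the ground state energy in a strong field \cite{CS,BCNS}.

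Our results stop short of the full physical picture. The constants are
not sharp, so we need $m$ large and do not identify $E_\infty$. We do
not decide whether the correlation with the initial condition tends to
zero. Finally, we treat only zero temperature, and a gap that is uniform
over all positive temperatures remains open.

\section{The limiting flow on trees}\label{sec-tree}

Set $\T_{-1}=\{0\}$ and
$\T_{n+1}=\R e_0\oplus\bigoplus_{p:\,a_p>0}\Sym^{p-1}\T_n$, where
symmetric powers inherit the inner product of tensor powers. These
spaces are finite dimensional and increasing, and $\T$ is the completion
of their union. Let $P_n$ be the orthogonal projection on $\T_n$.
Starting from $e_0$ and repeatedly forming normalized symmetric products
of basis vectors, we obtain an orthonormal basis indexed by finite
rooted trees. The trees of height at most $n$ span $\T_n$. From
\eqref{defE},
\begin{equation}\label{xiid}
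\la\xi(x),\xi(y)\ra=\nu'(\la x,y\ra),\qquad
P_{n+1}\xi(x)=\xi(P_nx),\qquad
\nabla\Ea(x)=\xi(x)+D\xi(x)^*x .
\end{equation}
In particular $\nabla\Ea$ maps $\T_n$ into $\T_{n+1}$. Each coordinate
of $\xi(x)$ is a non-negative multiple of a monomial in the coordinates
of $x$. Hence $\xi(x)$, $D\xi(x)z$ and $D\xi(x)^*z$ lie in $\T^+$
whenever $x$ and $z$ do. We write $\Ea=\sum_p\Ea_p$, with $\Ea_p$
homogeneous of degree $p$. Then $\Ea_p\ge0$ on $\T^+$ and
$\mu=\sum_pp\,\Ea_p$.

We say that an event holds {\it with high probability} if its
probability, with respect to $(H,x_0)$ and any auxiliary variables,
tends to one as $N\to\infty$. A random quantity is $o(1)$ if it tends to
zero in probability. By a standard net argument (see
\cite[Proposition 2.3]{HS1}), there is $A=A(\nu)<\infty$ such that with
high probability
\begin{equation}\label{smooth}
\sup_{|y|\le2}\|\nabla^jH(y)\|_{\rm op}\le A,\qquad j=1,2,3 .
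\end{equation}

For a subspace $U\subset\R^N$, with orthogonal projection $P_U$ and
$P_U^\perp=I-P_U$, put
$$
\nu_U(y,y')=\nu(\la y,y'\ra)-\nu(\la P_Uy,P_Uy'\ra)
-\nu'(\la P_Uy,P_Uy'\ra)\,\la P_U^\perp y,P_U^\perp y'\ra .
$$
The next lemma says that the part of the landscape explored from $x_0$
is a copy of $\Ea$, and that the rest of the disorder is untouched.

\begin{lem}\label{lem-embed}
Fix $n\ge-1$. For large $N$ there are a $\sigma$-field $\F$, an
$\F$-measurable linear isometry $\iota:\T_{n+1}\to\R^N$ with
$\iota e_0=x_0$, and a decomposition $H=h+H'$ with $h$ an
$\F$-measurable polynomial, such that the following hold for
$U=\iota\T_n$ and $V=\iota\T_{n+1}$.

\nn{\rm (i)} $h=h\circ P_V$, and the coefficients of the polynomial
$h\circ\iota-\Ea$ on $\T_{n+1}$ are $o(1)$.

\nn{\rm (ii)} Given $\F$, the field $H'$ is centered Gaussian with
covariance $N^{-1}\nu_U$.
\end{lem}
\prf For $n=-1$ take $\F=\sigma(x_0)$ and $h=0$. Suppose the lemma holds
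for $n$, and condition on $\F$. Write $H'=H'_0+H'_1+H''$, where the
three terms have degree $0$, $1$ and at least $2$ in $P_V^\perp y$.
Expanding $\nu_U$ in powers of $\la P_V^\perp y,P_V^\perp y'\ra$ shows
that they are independent, that $H''$ has covariance $N^{-1}\nu_V$, and
that $H_1'$ has covariance
$$
N^{-1}\big[\nu'(\la P_Vy,P_Vy'\ra)-\nu'(\la P_Uy,P_Uy'\ra)\big]
\la P_V^\perp y,P_V^\perp y'\ra .
$$
The coefficients of $H'_0\circ\iota$ have variance of order $1/N$. The
vectors $\xi(x)-\xi(P_nx)$, $x\in\T_{n+1}$, span
$\T_{n+2}\ominus\T_{n+1}$. So by \eqref{xiid},
$$
H'_1(y)=\big\la y,\,M\big(\xi(x)-\xi(P_nx)\big)\big\ra,\qquad
x=\iota^{-1}P_Vy,
$$
where $M:\T_{n+2}\ominus\T_{n+1}\to V^\perp$ has independent centered
Gaussian entries of variance $1/N$. Since $M^*M=I+o(1)$, the map
$M(M^*M)^{-1/2}$ extends $\iota$ to an isometry on $\T_{n+2}$.

Now add $H_0'$ and $H_1'$ to $\F$, replace $h$ by $h+H_0'+H_1'$, and
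replace $H'$ by $H''$. Then (ii) holds for $n+1$. So does (i), because
for $z\in\T_{n+2}$ and $x=P_{n+1}z$,
$$
\Ea(z)=\la z,\xi(x)\ra=\Ea(x)+\la z-x,\xi(x)-\xi(P_nx)\ra .
$$
\hfill\qed

\medskip
Both $H'$ and $\nabla H'$ vanish on $U$. Hence, uniformly over $x$ in
bounded subsets of $\T_n$,
\begin{equation}\label{copy}
H(\iota x)=\Ea(x)+o(1),\qquad
\nabla H(\iota x)=\nabla h(\iota x)=\iota\nabla\Ea(x)+o(1).
\end{equation}
Applying this to multiples of $x$ gives the same relations between each
homogeneous component of $H$ and the corresponding $\Ea_p$. Note also
that by (i), $H'$ satisfies \eqref{smooth} with a larger constant.

\begin{lem}\label{lem-alg}
Let $Q$ be a set of degrees and $\nu_Q(r)=\sum_{p\in Q}a_p^2r^p$. Then
$\sum_{p\in Q}\Ea_p(x)\le\ALG(\nu_Q)$ for every unit vector $x\in\T$.
\end{lem}
\prf Let $\xi_Q$ be the part of $\xi$ with $p\in Q$. Put $q_n=|P_nx|^2$
and $I_n=\int_{q_{n-1}}^{q_n}\sqrt{\nu_Q''}$. By \eqref{xiid}, the
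projection of $\xi_Q(x)$ on $\T_{n+1}\ominus\T_n$ has squared norm
$$
\nu_Q'(q_n)-\nu_Q'(q_{n-1})\le I_n\sqrt{\nu_Q''(q_n)}\,.
$$
The projection of $x$ has squared norm $q_{n+1}-q_n$, and
$(q_{n+1}-q_n)\sqrt{\nu_Q''(q_n)}\le I_{n+1}$. By the Cauchy--Schwarz
inequality,
$\la x,\xi_Q(x)\ra\le\sum_{n\ge0}\sqrt{I_nI_{n+1}}\le\sum_{n\ge0}I_n
=\ALG(\nu_Q)$.
\hfill\qed

\medskip
\nn{\bf Proof of Proposition \ref{prop-limit}.}
The vector field $g$ is Lipschitz on bounded sets and tangent to the
unit sphere, so $X_t$ exists for all times and has norm one. With
$\Lambda_t=\exp\int_0^t\mu(X_s)ds$, the path $Y_t=\Lambda_tX_t$ solves
$\dot Y_t=\Lambda_t\nabla\Ea(Y_t/\Lambda_t)$. The right side maps $\T^+$
into itself, so Picard iteration shows that $X_t\in\T^+$.

Clearly $E(0)=0$ and $E'=|g(X_t)|^2$. A solution that meets a zero of
$g$ is constant, whereas $g(e_0)=\xi(e_0)\ne0$. Hence $E'>0$. Lemma
\ref{lem-alg} gives $E_\infty\le\ALG(\nu)$.

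Fix $T<\infty$. As $n\to\infty$, the projections $P_n$ converge to the
identity uniformly on the compact sets $\{X_t:t\le T\}$ and
$\{g(X_t):t\le T\}$. By \eqref{copy}, the path $\iota P_nX_t$ therefore
solves \eqref{flow} up to an error that is arbitrarily small for large
$n$, plus $o(1)$. By \eqref{smooth} and Gronwall's lemma, for each
$\eps>0$ and all large $n$,
\begin{equation}\label{track}
\sup_{t\le T}|x_t-\iota P_nX_t|\le\eps\qquad\mbox{with high probability.}
\end{equation}
The stated limits follow from \eqref{track}, \eqref{copy} and
\eqref{smooth}.
\hfill\qed

\section{Marginal stability of almost critical points}\label{sec-marg}

Multiplying $H$ by a constant only changes the units of energy and time.
In Sections \ref{sec-marg}--\ref{sec-entropy} we therefore assume that
$\nu''(1)=1$. Then
\begin{equation}\label{nubd}
\nu'(1)\le1,\qquad \nu''(r)\le r^{m-2},\qquad
\nu'''(r)\le(m-2)\nu''(r)\qquad\mbox{for }r\ge1 .
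\end{equation}

We test the gradient against vectors supported on higher and higher
trees. This produces a perturbed Chebyshev recursion, which oscillates
if $\mu<2$ and grows exponentially if $\mu>2$. Neither behavior is
possible.

\medskip
\nn{\bf Proof of Proposition \ref{prop-marg}.}
Write $D=D\xi(x)$ and $\mu=\mu(x)$, which is non-negative.
Differentiating the first identity in \eqref{xiid} gives
$$
\la Dz,\xi(x)\ra=\la z,x\ra,\qquad
|Dz|^2=|z|^2+\nu'''(1)\la z,x\ra^2 .
$$
For $n\ge0$ let $z_n=D^nx\in\T^+$, $c_n=\la z_n,x\ra\ge0$ and
$S_n^2=\sum_{j=0}^nc_j^2$. Since $c_0=1$,
$$
|z_n|^2=1+\nu'''(1)\sum_{j=0}^{n-1}c_j^2\le mS_n^2 .
$$
Put $c_{-1}=\Ea(x)$, so that $c_{-1}\le|\xi(x)|\le1$. By \eqref{xiid},
$\la z_n,g(x)\ra=c_{n-1}+c_{n+1}-\mu c_n$. Hence
\begin{equation}\label{cheb}
|c_{n+1}+c_{n-1}-\mu c_n|\le\eps S_n,\qquad n\ge0 .
\end{equation}
Take $\eps_*=10^{-1}8^{-5/2}$. It suffices to show that if
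$\kappa\in(0,1]$ and $\eps\le\eps_*\kappa^{5/4}$, then $|\mu-2|<\kappa$.

\smallskip
\nn$\bullet$ {\it Suppose that $\mu\le2-\kappa$.}
Then $\mu=2\cos\omega$ with $\sqrt\kappa\le\omega\le\pi/2$. Let
$L=\lceil2\pi/\sqrt\kappa\,\rceil\le8/\sqrt\kappa$ and
$M=\max_{0\le n\le L}c_n\ge1$. Let $\bar c_n=B\cos(n\omega+\varphi)$,
with $B\ge0$, be the solution of the unperturbed recursion that agrees
with $c_n$ at $n=0,1$. The fundamental solution of this recursion is
$\sin(j\omega)/\sin\omega$, which is at most $j$ in absolute value. So
\eqref{cheb} gives
$$
|c_n-\bar c_n|\le L^2\eps\sqrt L\,M\le M/10,\qquad 0\le n\le L .
$$
In particular $B\ge9M/10$. The angles $n\omega+\varphi$, $0\le n\le L$,
go once around the circle in steps of at most $\pi/2$. Thus
$\bar c_n\le-B/\sqrt2$ for some $n\le L$, and then $c_n<0$. This is a
contradiction.

\smallskip
\nn$\bullet$ {\it Suppose that $\mu\ge2+\kappa$.}
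The increments $d_n=c_n-c_{n-1}$ satisfy $d_0\ge0$ and
$$
d_{n+1}\ge d_n+\kappa c_n-\eps S_n .
$$
Let $L=\lceil2/\sqrt\kappa\,\rceil\le3/\sqrt\kappa$. We claim that
$S_n^2\le2Lc_n^2$ for all $n$. This holds for $n=0$. If it holds up to
$n$, then $\eps S_j\le\kappa c_j/2$, and so
$d_{j+1}\ge d_j+\kappa c_j/2$, for $j\le n$. Hence
$c_0\le\cdots\le c_{n+1}$, and
$$
c_{j+L}\ge(1+\kappa L^2/4)c_j\ge2c_j\qquad\mbox{whenever }j+L\le n+1 .
$$
Summing a geometric series gives $S_{n+1}^2\le\frac43Lc_{n+1}^2$, which
proves the claim.

Consequently $c_n\ge|z_n|/\sqrt{2Lm}$ and $c_n\ge1$ for all $n$. On the
other hand, the second identity in \eqref{xiid} gives
$P_nDz=D\xi(P_{n-1}x)P_{n-1}z$, so by induction $z_n$ is orthogonal to
$\T_{n-1}$. Thus $c_n\le|z_n|\,|x-P_{n-1}x|$, which is a contradiction
for large $n$.
\hfill\qed

\section{Counting nearby almost critical points}\label{sec-count}

We prove Proposition \ref{prop-cover} by constructing a measure $W$ on
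$\R^N$ that gives almost the same mass to a small ball and to a large
ball around a typical value of $x_t$. A large ball then has room for
only a few disjoint small ones.

Choose $\ell_*>0$ with $2\ell_*^5\le\eps_*^2$ and $900\ell_*\le1/2$. Fix
$\ell\in(0,\ell_*)$, an integer $n$, and a unit vector
$x\in\T_n\cap\T^+$ such that
\begin{equation}\label{small}
m|g(x)|^2\le2\ell^5 .
\end{equation}
In this section the constants implied by $O(\cdot)$ are universal. By
Proposition \ref{prop-marg}, $\mu(x)=2+O(\ell^2)$. Define
\begin{equation}\label{param}
\begin{gathered}
\Delta=\frac\ell m,\qquad \eta^2=4\ell\Delta,\qquad k=\nu''(1+\Delta),\\
\chi^2=\frac{\Delta}{\nu'(1+\Delta)-\nu'(1)+\eta^2},\qquad
\lambda=\mu(x)+\chi(k-1),
\end{gathered}
\end{equation}
with $\chi>0$. By \eqref{nubd}, $1\le k\le e^\ell<1+4\ell\le\chi^{-2}\le
k+4\ell$. Therefore
\begin{equation}\label{tau}
\tau:=\chi\sqrt k<1,\qquad \tau=1+O(\ell).
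\end{equation}
Since
$\lambda-2\sqrt k=\mu(x)-2+(\sqrt k-1)\big(\chi(\sqrt k+1)-2\big)$, we
can write
\begin{equation}\label{defb}
\lambda=(2+b)\sqrt k,\qquad b=O(\ell^2).
\end{equation}
The measure is
$$
W(dy)={\bf 1}\Big\{\big||y|^2-1-\Delta\big|\le\frac1N\Big\}
\exp\Big(-\frac{N}{2\eta^2}\,|\nabla H(y)-\lambda y|^2\Big)\,dy .
$$
It depends on $H$, but not on $x_0$. Put
$$
w_N=\frac12\log\frac{2\pi\eta^2}{kN}-\frac12-b .
$$
Let $\F,\iota,U,V,h,H'$ be as in Lemma \ref{lem-embed}, and let
$N'=N-\dim V$. We write $B(z,r)$ for the closed ball in $\R^N$ with
center $z$ and radius $r$.

\subsection{The mass of a large ball}

\begin{lem}\label{lem-upper}
With high probability,
$W(B(\iota x,30\sqrt\Delta))\le e^{N(w_N+K\ell^3)}$.
\end{lem}
\prf Condition on $\F$. Let $y$ be a point of the ball that lies in the
support of $W$. Write $y=v+\delta$ with $v\in V$ and $\delta\in V^\perp$,
so that $\rho:=|\delta|^2\le900\Delta$. Let $k'=\nu''(|y|^2)$, which
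tends to $k$ uniformly in $y$.

Since $\nabla h(y)\in V$, the vector $P_V^\perp\nabla H(y)$ is centered
Gaussian in $V^\perp$. Its covariance is
$N^{-1}(d\,I+k'\delta\delta^*)$, where by \eqref{nubd}
$$
d=\nu'(|y|^2)-\nu'(|P_Uy|^2)\ge\nu'(|y|^2)-\nu'(|y|^2-\rho)
\ge k'\rho\,(1-m\rho).
$$
Thus $\theta:=(d+\eta^2)/(k'\rho)\ge1-900\ell$. We discard the component
of $\nabla H(y)-\lambda y$ in $V$ and compute a Gaussian integral. This
bounds the conditional expectation of the density of $W$ at $y$ by
$$
\Big(\frac{\eta^2}{d+\eta^2}\Big)^{N'/2}
\exp\Big(-\frac{N\lambda^2\rho}{2(d+\eta^2+k'\rho)}\Big).
$$
Polar coordinates in $V^\perp$ contribute a factor $\rho^{N'/2-1}$, and
the product of the two is at most
$$
\exp\Big\{(N'-2)\Big[\frac12\log\frac{\eta^2}{k'}-\frac12\log\theta
-\frac{\lambda^2}{2k'(1+\theta)}\Big]\Big\}.
$$
The unit sphere of $V^\perp$ has area $(2\pi e/N)^{N/2}e^{o(N)}$, and
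$(v,\rho)$ ranges over a bounded set of fixed dimension. Therefore
\begin{equation}\label{firstmom}
\frac1N\log\E\big[W(B(\iota x,30\sqrt\Delta))\,\big|\,\F\big]\le
\frac12\log\frac{2\pi\eta^2}{kN}+\frac12
+\sup_{\theta\ge1-900\ell}f(\theta)+o(1),
\end{equation}
where
$$
f(\theta)=-\frac12\log\theta-\frac{(2+b)^2}{2(1+\theta)},\qquad
f'(\theta)=\frac{(4b+b^2)\theta-(\theta-1)^2}{2\theta(1+\theta)^2}.
$$
By \eqref{defb}, $f'<0$ on $[1+K\ell,\infty)$ and $f'=O(\ell^2)$ on
$[1-900\ell,1+K\ell]$. So the supremum in \eqref{firstmom} is at most
$f(1)+O(\ell^3)\le-1-b+O(\ell^3)$. Markov's inequality completes the
proof.
\hfill\qed

\subsection{The mass of a small ball}

We use the following result, which is the case $h=0$ of
\cite[Theorem 1.1]{BCNS}; see also \cite[Proposition 1]{CS}. Let $\zeta$
be a polynomial of degree at least two, with non-negative coefficients
and $\zeta(0)=0$. A linear term is allowed. If $F$ is a centered
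Gaussian field on $S^{N-1}$ with covariance
$N^{-1}\zeta(\la\omega,\omega'\ra)$, then
\begin{equation}\label{trivial}
\zeta'(1)>\zeta''(1)\quad\Longrightarrow\quad
\max_\omega F(\omega)=\sqrt{\zeta'(1)}+o(1).
\end{equation}

\begin{lem}\label{lem-lower}
With high probability,
$W(B(\iota x,2\sqrt\Delta))\ge e^{N(w_N-K\ell^3)}$.
\end{lem}
\prf We apply a random force, locate the resulting equilibrium point
near $\iota x$, and then change variables from the force to the point.

\smallskip
\nn$\bullet$ {\it The equilibrium point.}
Given $\F$, let $u$ be a centered Gaussian vector in $V^\perp$ with
covariance $N^{-1}I$, independent of $H'$. For $v\in V$, for $s,t>0$ and
for $\omega$ in the unit sphere of $V^\perp$, set
$$
F(v,s,t;\omega)=H'(v+s\omega)+st\la u,\omega\ra,\qquad
\Psi_N(v,s,t)=\max_\omega F(v,s,t;\omega).
$$
We have $H'(v)=o(1)$. As a function of $\omega$, the field $F-H'(v)$ has
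covariance $N^{-1}\zeta(\la\omega,\omega'\ra)$, with
$$
\zeta(r)=\nu(|v|^2+s^2r)-\nu(|v|^2)+\big(t^2-\nu'(|P_Uv|^2)\big)s^2r .
$$
At the base point $(v,s,t)=(\iota x,\sqrt\Delta,\eta)$ we have
$\zeta'(1)=\Delta^2/\chi^2>\Delta^2k=\zeta''(1)$, by \eqref{tau}.
Identify $V$ with $\T_{n+1}$ through $\iota$. Then by \eqref{trivial},
at every fixed point near the base point,
$$
\Psi_N(v,s,t)=\psi(v,s,t)+o(1),\qquad
\psi=s\big(\nu'(|v|^2+s^2)-\nu'(|P_Uv|^2)+t^2\big)^{1/2}.
$$

Let $\omega_*$ be a maximizer at the base point. Put
$\delta_*=\sqrt\Delta\,\omega_*$ and $y_*=\iota x+\delta_*$. The function
$F(\cdot\,;\omega_*)$ lies below $\Psi_N$ and touches it at the base
point. Its second derivatives are bounded with high probability, by
\eqref{smooth}. Comparing difference quotients on both sides of the base
point, we see that its gradient there equals $\nabla\psi+o(1)$. The
Lagrange condition for $\omega_*$ reads
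\begin{equation}\label{lagr}
P_V^\perp\nabla H'(y_*)+\eta u=\Lambda_*\delta_*
\end{equation}
for some real $\Lambda_*$. With $\lambda_*:=\chi^{-1}+\chi k$, the
derivatives in $v$, $s$ and $t$ give, in this order,
$$
P_V\nabla H'(y_*)=\chi(k-1)\iota x+o(1),\qquad
\Lambda_*=\lambda_*+o(1),\qquad
\la u,\delta_*\ra=\chi\eta+o(1).
$$
Also $\nabla h(y_*)=\nabla h(\iota x)$. So by \eqref{copy} and the
definition of $\lambda$,
$$
\nabla H(y_*)-\lambda y_*=\iota g(x)+(\lambda_*-\lambda)\delta_*-\eta u+o(1).
$$
The squared norm of this vector is $R+o(1)$, where
$$
R=|g(x)|^2+\eta^2-2(\lambda_*-\lambda)\chi\eta^2+(\lambda_*-\lambda)^2\Delta .
$$
By \eqref{tau} and \eqref{defb},
$(\lambda_*-\lambda)\chi=(1-\tau)^2-b\tau=O(\ell^2)$. Together with
\eqref{small} and \eqref{param}, this yields
\begin{equation}\label{Rest}
\frac R{2\eta^2}=\frac12-(1-\tau)^2+b+O(\ell^3).
\end{equation}

\smallskip
\nn$\bullet$ {\it The change of variables.}
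Fix $\eps>0$. Let $\G$ be the set of $\delta\in V^\perp$ with
$|\delta|^2=\Delta$ and
$$
|\nabla H(\iota x+\delta)-\lambda(\iota x+\delta)|^2\le R+\eps .
$$
On $\G\times[\lambda_*-\eps,\lambda_*+\eps]$ consider the map
$\Gamma(\delta,\Lambda)=\Lambda\delta-P_V^\perp\nabla H'(\iota x+\delta)$,
which does not depend on $u$. By \eqref{lagr}, with high probability
$\eta u$ belongs to the image of $\Gamma$ and $|u|^2\ge1-\eps$. Hence,
with high probability, this event has conditional probability at least
$1/2$ given $\F$ and $H'$. Bounding the density of $\eta u$ on this
event, we obtain
\begin{equation}\label{image}
{\rm vol}({\rm Im}\,\Gamma)\ge
\frac12\Big(\frac{2\pi\eta^2}N\Big)^{N'/2}e^{N(1-\eps)/2}.
\end{equation}
The Jacobian of $\Gamma$ is $\sqrt\Delta\,|\det(\Lambda I-M(\delta))|$,
where $M(\delta)$ is the compression of $\nabla^2H'(\iota x+\delta)$ to
$V^\perp\cap\delta^\perp$.

We bound this determinant uniformly, as in \cite{Su}. For fixed $\delta$
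with $|\delta|^2=\Delta$, the matrix $M(\delta)$ is a GOE matrix with
off-diagonal variance $k/N$. Let $\varrho$ be the semicircle law on
$[-2\sqrt k,2\sqrt k]$. The function
$\varphi(z)=\frac12\log((\lambda_*-z)^2+\eps)$ is Lipschitz. So by
Gaussian concentration \cite{GZ}, $N^{-1}{\rm tr}\,\varphi(M(\delta))$
exceeds $\int\varphi\,d\varrho+\eps$ with probability at most
$e^{-cN^2}$, where $c>0$ does not depend on $\delta$ or $N$. By
\eqref{smooth} and eigenvalue interlacing, this normalized trace is a
Lipschitz function of $\delta$, up to an error of order $1/N$. A union
bound over a net therefore gives the same estimate, with $2\eps$ in
place of $\eps$, for all $\delta$ at once.

Further, $\log|\Lambda-z|\le\varphi(z)+\sqrt\eps$ when
$|\Lambda-\lambda_*|\le\eps$. Since $\lambda_*=\chi^{-1}+\chi k$ with
$\tau<1$, we have
$\int\log|\lambda_*-z|\,\varrho(dz)=-\log\chi+\tau^2/2$. Thus, with high
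probability,
\begin{equation}\label{detbd}
\sup_{\delta,\Lambda}\frac1N\log|\det(\Lambda I-M(\delta))|
\le-\log\chi+\frac{\tau^2}2+o_\eps(1),
\end{equation}
where $o_\eps(1)$ is deterministic and tends to zero with $\eps$. The
area formula, \eqref{image} and \eqref{detbd} show that with high
probability
$$
\frac1N\log{\rm area}(\G)\ge\frac12\log\frac{2\pi\eta^2}{kN}+\frac12
+\log\tau-\frac{\tau^2}2-o_\eps(1).
$$

\smallskip
\nn$\bullet$ {\it Conclusion.}
Consider the points $y=\iota x+v+s\delta$ with $\delta\in\G$, $v\in V$,
$|v|\le N^{-2}$ and $|s-1|\le N^{-2}$. They fill a volume
${\rm area}(\G)e^{o(N)}$. They lie in $B(\iota x,2\sqrt\Delta)$ and in
the support of $W$, and by \eqref{smooth} they satisfy
$|\nabla H(y)-\lambda y|^2\le R+2\eps$. Using \eqref{Rest}, we get
$$
\frac1N\log W(B(\iota x,2\sqrt\Delta))\ge\frac12\log\frac{2\pi\eta^2}{kN}
+\log\tau-\frac{\tau^2}2+(1-\tau)^2-b-K\ell^3-o_\eps(1).
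$$
Finally, $\log\tau-\tau^2/2+(1-\tau)^2=-\frac12+O(|1-\tau|^3)$. The lemma
follows from \eqref{tau} on taking $\eps$ small.
\hfill\qed

\medskip
\nn{\bf Proof of Proposition \ref{prop-cover}.}
Any subset of $\R^N$ of diameter $2r$ is the union of $9^N$ sets of
diameter at most $r$. This settles the case $\ell\ge\ell_*$, with
$G=S^{N-1}$.

If $\ell(t)\le\ell<\ell_*$, then $m|g(X_t)|^2\le\ell^5$. For large $n$,
the vector $x=P_nX_t/|P_nX_t|$ lies in $\T^+$ and satisfies
\eqref{small}. By \eqref{track} we may also assume that
$|x_t-\iota x|\le\sqrt\Delta$ with high probability. Lemmas
\ref{lem-upper} and \ref{lem-lower} then show that with high probability
\begin{equation}\label{doubling}
W(B(x_t,3\sqrt\Delta))\ge e^{N(w_N-K\ell^3)},\qquad
W(B(x_t,29\sqrt\Delta))\le e^{N(w_N+K\ell^3)} .
\end{equation}
Let $G$ be the set of $x_0$ for which \eqref{doubling} holds. It is
typical by Fubini's theorem. The measure $W$ is the same for all these
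$x_0$.

Given a subset of $\phi_t(G)$ of diameter at most $24\sqrt\Delta$, choose
in it a maximal family of points at mutual distances greater than
$6\sqrt\Delta$. The balls of radius $3\sqrt\Delta$ around them are
disjoint, and they all lie within distance $27\sqrt\Delta$ of any one of
the points. By \eqref{doubling}, the family has at most $e^{2KN\ell^3}$
members. The balls of radius $6\sqrt\Delta$ around them cover the subset.
\hfill\qed

\section{Getting the entropy bound}\label{sec-entropy}

We have no control on the regularity of $\ell(t)$, so we choose the
steps by means of a regularized scale. The times $s_i$ in the next lemma
need not be increasing.

\begin{lem}\label{lem-chain}
For each $T\ge0$ there are times $s_0,\ldots,s_n\in[0,T]$ and scales
$\ell_i\in[\ell(s_i),\ell_*]$ such that
\begin{equation}\label{budget}
\sum_{i=0}^{n-1}\ell_i^3\le23\,mE(T),
\end{equation}
such that $|X_0-X_{s_0}|$ and $|X_T-X_{s_n}|$ are at most
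$\frac54m^{-1/2}$, and such that for $i<n$,
$$
\sqrt{\ell_{i+1}}\le\tfrac54\sqrt{\ell_i},\qquad
|X_{s_{i+1}}-X_{s_i}|\le\tfrac52\sqrt{\ell_i/m}\,.
$$
\end{lem}
\prf Let $\varsigma(t)=\sqrt m\int_0^t|g(X_s)|ds$ be the rescaled arc
length. For $t\le T$ define
$$
L(t)=\min_{0\le s\le T}\max\big\{\ell(s),(\varsigma(t)-\varsigma(s))^2\big\}.
$$
Then $L(t)\le\ell(t)\le\ell_*$, and $\sqrt L$ is a $1$-Lipschitz function
of $\varsigma$. Also $L$ is bounded away from zero, because $\ell(\cdot)$
is continuous and positive.

Set $t_0=0$ and $\ell_i=L(t_i)$. Define $t_{i+1}$ by
$\varsigma(t_{i+1})=\varsigma(t_i)+\frac14\sqrt{\ell_i}$, as long as this
is at most $\varsigma(T)$, and let $t_n$ be the last time so obtained.
Let $s_i$ attain the minimum that defines $L(t_i)$. Then
$\ell(s_i)\le\ell_i$ and $|X_{s_i}-X_{t_i}|\le\sqrt{\ell_i/m}$.

On $[t_i,t_{i+1}]$ the function $\sqrt L$ stays between
$\frac34\sqrt{\ell_i}$ and $\frac54\sqrt{\ell_i}$. This gives the bound on
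$\ell_{i+1}$, and the bounds on distances follow from the triangle
inequality. It also gives $\ell(t)\ge\ell_i/2$ on that interval, so that
$m|g(X_t)|^2\ge(\ell_i/2)^5$ there. Hence
$$
m\big(E(t_{i+1})-E(t_i)\big)=\int_{t_i}^{t_{i+1}}\sqrt m\,|g(X_t)|\,d\varsigma(t)
\ge\Big(\frac{\ell_i}2\Big)^{5/2}\frac{\sqrt{\ell_i}}4\ge\frac{\ell_i^3}{23}.
$$
Summing over $i$ proves \eqref{budget}.
\hfill\qed

\medskip
\nn{\bf Proof of Theorem \ref{theo-entropy}.}
Take $s_i$ and $\ell_i$ from Lemma \ref{lem-chain}, and let $j\ge0$ be
the least integer with $4^j\ell_n\ge1$. Apply Proposition
\ref{prop-cover} to the pairs $(t,\ell)=(s_i,\ell_i)$, $i<n$, and to the
pairs $(s_n,4^i\ell_n)$, $0\le i\le j$. Let $G$ be the intersection of
the resulting typical sets with the set of $x_0$ for which
\begin{equation}\label{steps}
|x_0-x_{s_0}|\le\frac2{\sqrt m},\qquad |x_T-x_{s_n}|\le\frac2{\sqrt m},\qquad
|x_{s_{i+1}}-x_{s_i}|\le3\sqrt{\frac{\ell_i}m}\quad(i<n).
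\end{equation}
The last set is typical by Proposition \ref{prop-limit}. The number of
sets involved does not depend on $N$, so $G$ is typical.

Fix $z\in\R^N$ and let $G_z=\{x_0\in G:|x_T-z|\le m^{-1/2}\}$. By
\eqref{steps}, the diameter of $\phi_{s_n}(G_z)$ is at most $6m^{-1/2}$.
Use Proposition \ref{prop-cover} at time $s_n$, successively with
$\ell=4^j\ell_n,\ldots,4\ell_n,\ell_n$. Since
$\sum_{i\le j}\min\{4^i\ell_n,1\}^3\le3$, this splits $G_z$ into at most
$e^{3KN}$ pieces whose images under $\phi_{s_n}$ have diameter at most
$12\sqrt{\ell_n/m}$.

Suppose that the image of a piece under $\phi_{s_{i+1}}$ has diameter at
most $12\sqrt{\ell_{i+1}/m}$, which is at most $15\sqrt{\ell_i/m}$. By
\eqref{steps}, its image under $\phi_{s_i}$ has diameter at most
$21\sqrt{\ell_i/m}$. Proposition \ref{prop-cover} splits it into at most
$e^{KN\ell_i^3}$ pieces whose images under $\phi_{s_i}$ have diameter at
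most $12\sqrt{\ell_i/m}$.

We repeat this for $i=n-1,\ldots,0$. By \eqref{budget}, the final number
of pieces is at most $\exp\{KN(3+23mE(T))\}$. By \eqref{steps}, each of
them has diameter at most $16m^{-1/2}$ at time zero, and hence
$\sigma$-measure at most $(16m^{-1/2})^{N-1}$. This proves
\eqref{secondlaw} when $\nu''(1)=1$, and the general case follows by
scaling.
\hfill\qed

\section{Bounds on the limiting energy}\label{sec-energy}

We return to general $\nu''(1)$. To pass from balls to arbitrary sets,
we add a little noise to the position at time $T$. Let $Z$ be an
independent centered Gaussian vector in $\R^N$ with covariance
$N^{-1}I$, and put
$$
y_T=\alpha x_T+m^{-1/2}Z,\qquad \alpha=(1-1/m)^{1/2}.
$$
Then $|y_T|=1+o(1)$, and $|y_T-x_T|\le2m^{-1/2}$ with high probability.

\begin{lem}\label{lem-avoid}
Let $\Omega\subset\{y:|y|^2\le2\}$ be a random set determined by $H$.
Suppose that for large $N$, every fixed point $y$ satisfies
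$\P(y\in\Omega)\le e^{-N(\Sigma(T)+4)}$. Then $y_T\notin\Omega$ with high
probability.
\end{lem}
\prf Let $G$ be as in Theorem \ref{theo-entropy}. Given $H$ and $x_0$,
the density of $y_T$ is at most $(Nm/2\pi)^{N/2}$. If $|Z|\le2$, then
$x_T\in B(y_T/\alpha,3m^{-1/2})$, and such a ball is covered by $7^N$
balls of radius $m^{-1/2}$. So by \eqref{secondlaw},
$$
\P(y_T\in\Omega,\ x_0\in G,\ |Z|\le2)\le
7^Ne^{N\Sigma(T)}\Big(\frac N{2\pi}\Big)^{N/2}\E\,{\rm vol}(\Omega).
$$
The ball $\{|y|^2\le2\}$ has volume at most $e^N(2\pi/N)^{N/2}$. The right
side is therefore at most $(7e^{-3})^N$, which tends to zero.
\hfill\qed

\medskip
\nn{\bf Proof of Theorem \ref{theo-energy}.}

\nn$\bullet$ {\it Part {\rm (a)}.}
Since $\int_0^\infty|g(X_t)|^2dt<\infty$, the gradient tends to zero
along some sequence of times. Along this sequence
$\mu(X_t)\to2\sqrt{\nu''(1)}$, by Proposition \ref{prop-marg}. On $\T^+$
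we have $\mu=\sum_pp\,\Ea_p\le m\Ea$, and the lower bound follows.

For the upper bound, fix $T>0$. We first find the energy of $y_T$. Apply
Lemma \ref{lem-embed} and let $y=\alpha\iota P_nX_T+m^{-1/2}Z$. This point
is determined by $\F$ and $Z$, so $H'(y)=o(1)$. Also $P_VZ=o(1)$, so
$h(y)=\Ea(\alpha P_nX_T)+o(1)$. Letting $n\to\infty$ and using
\eqref{track} and \eqref{smooth}, we find that
$$
H(y_T)=\Ea(\alpha X_T)+o(1),\qquad
\Ea(\alpha X_T)\ge\alpha^mE(T)\ge\tfrac12E(T).
$$
Choose $r_0\in(1,2)$ with $\nu(r_0)\le2\nu(1)$, and let
$\Omega=\{y:|y|^2\le r_0,\ H(y)\ge E(T)/3\}$. Then $y_T\in\Omega$ with
high probability, whereas for fixed $y$,
$$
\P(y\in\Omega)\le\exp\Big(-\frac{NE(T)^2}{36\,\nu(1)}\Big).
$$
By Lemma \ref{lem-avoid},
$$
E(T)^2\le36\,\nu(1)(\Sigma(T)+4)\le
K\nu(1)\Big(1+\frac{m\,E(T)}{\sqrt{\nu''(1)}}\Big).
$$
Hence $E(T)\le K\sqrt{\nu(1)}+Km\nu(1)/\sqrt{\nu''(1)}$. Since
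$\nu''(1)\le m^2\nu(1)$, the first term is bounded by the second.

\smallskip
\nn$\bullet$ {\it Part {\rm (b)}.}
Let $m$ exceed the degree of $\nu_0$. Let $H^0$ and $\Ea^0$ be the parts
of $H$ and $\Ea$ of degree less than $m$. All constants in this part
depend only on $\nu_0$ and $a$.

By Lemma \ref{lem-alg}, $E(T)\le\ALG(\nu_0)+2a$. Also
$\sqrt{\nu''(1)}\ge am/2$. Thus $\Sigma(T)\le\Sigma_0$ for a constant
$\Sigma_0$, whatever the values of $m$ and $T$.

Let $\nabla^\perp H^0(y)$ be the projection of $\nabla H^0(y)$ on
$y^\perp$. For fixed $y$ it is a centered Gaussian vector in $y^\perp$
with covariance $N^{-1}\nu_0'(|y|^2)I$. Consequently there is a constant
$\delta_0>0$ such that, for large $N$,
$$
\P\big(|\nabla^\perp H^0(y)|\le\delta_0\big)\le e^{-N(\Sigma_0+4)}
\qquad\mbox{whenever }\ \tfrac12\le|y|^2\le2 .
$$
By Lemma \ref{lem-avoid}, $|\nabla^\perp H^0(y_T)|>\delta_0$ with high
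probability. By \eqref{smooth} for the model $\nu_0$, the map
$\nabla^\perp H^0$ is Lipschitz near the unit sphere, with a constant that
does not depend on $m$. Since $|y_T-x_T|\le2m^{-1/2}$, we deduce that for
large $m$ and every $T$, with high probability
$|\nabla^\perp H^0(x_T)|\ge\delta_0/2$.

By \eqref{copy} and \eqref{track}, the spherical gradient of $\Ea^0$ at
$X_T$ then has norm at least $\delta_0/2$. The second derivative of
$\Ea^0$ along great circles is bounded in terms of $\nu_0$ alone. So a
short step in the direction of this gradient increases $\Ea^0$ by at
least a constant $2\eps_0>0$. Applying Lemma \ref{lem-alg} at the point
so reached gives $\Ea^0(X_T)\le\ALG(\nu_0)-2\eps_0$. Applying it also to
$\Ea_m$, we obtain
$$
E_\infty\le\ALG(\nu_0)+2a-2\eps_0 .
$$
On the other hand, with $r_m=1-m^{-1/2}$,
$$
\ALG(\nu)\ge\int_0^{r_m}\sqrt{\nu_0''(r)}\,dr
+\int_{r_m}^1a\sqrt{m(m-1)}\,r^{m/2-1}dr .
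$$
The right side tends to $\ALG(\nu_0)+2a$ as $m\to\infty$, which proves
(b).

\smallskip
\nn$\bullet$ {\it Part {\rm (c)}.}
Here $\nu(1)=1$ and $\nu''(1)\ge m^2/4$, so $E_\infty\le K$ by (a). For
$p=2^i$ with $1\le i\le n$, and for $1-1/p\le r\le1-1/(2p)$,
$$
\nu''(r)\ge\frac{p(p-1)}{2n}\Big(1-\frac1p\Big)^{p-2}\ge\frac{p^2}{4en}.
$$
These $n$ intervals do not overlap, and each contributes at least
$1/(4\sqrt{en})$ to $\ALG(\nu)$. Hence $\ALG(\nu)\ge\sqrt n/7$.
\hfill\qed

\begin{thebibliography}{99}

\bibitem{ABC} A. Auffinger, G. Ben Arous, J. \v{C}ern\'y.
Random matrices and complexity of spin glasses.
{\it Comm. Pure Appl. Math.} {\bf 66} (2013), 165--201.

\bibitem{BCNS} D. Belius, J. \v{C}ern\'y, S. Nakajima, M. Schmidt.
Triviality of the geometry of mixed $p$-spin spherical Hamiltonians with
external field. {\it J. Stat. Phys.} {\bf 186} (2022); arXiv:2104.06345.

\bibitem{BDG} G. Ben Arous, A. Dembo, A. Guionnet.
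Cugliandolo--Kurchan equations for dynamics of spin-glasses.
{\it Probab. Theory Related Fields} {\bf 136} (2006), 619--660.

\bibitem{BGJ} G. Ben Arous, R. Gheissari, A. Jagannath.
Bounding flows for spherical spin glass dynamics.
{\it Comm. Math. Phys.} {\bf 373} (2020), 1011--1048.

\bibitem{Bo} E. Bolthausen.
An iterative construction of solutions of the TAP equations for the
Sherrington--Kirkpatrick model.
{\it Comm. Math. Phys.} {\bf 325} (2014), 333--366.

\bibitem{CS} W.-K. Chen, A. Sen.
Parisi formula, disorder chaos and fluctuation for the ground state
energy in the spherical mixed $p$-spin models.
{\it Comm. Math. Phys.} {\bf 350} (2017), 129--173.

\bibitem{CHS} A. Crisanti, H. Horner, H.-J. Sommers.
The spherical $p$-spin interaction spin-glass model: the dynamics.
{\it Z. Phys. B} {\bf 92} (1993), 257--271.

\bibitem{CK} L. F. Cugliandolo, J. Kurchan.
Analytical solution of the off-equilibrium dynamics of a long-range
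spin-glass model. {\it Phys. Rev. Lett.} {\bf 71} (1993), 173--176.

\bibitem{CKP} L. F. Cugliandolo, J. Kurchan, L. Peliti.
Energy flow, partial equilibration, and effective temperatures in
systems with slow dynamics. {\it Phys. Rev. E} {\bf 55} (1997), 3898.

\bibitem{DGM} A. Dembo, A. Guionnet, C. Mazza.
Limiting dynamics for spherical models of spin glasses at high
temperature. {\it J. Stat. Phys.} {\bf 126} (2007), 781--815.

\bibitem{EM} A. El Alaoui, A. Montanari.
Algorithmic thresholds in mean field spin glasses. arXiv:2009.11481.

\bibitem{EMS} A. El Alaoui, A. Montanari, M. Sellke.
Optimization of mean-field spin glasses.
{\it Ann. Probab.} {\bf 49} (2021), 2922--2960.

\bibitem{FFR} G. Folena, S. Franz, F. Ricci-Tersenghi.
Rethinking mean-field glassy dynamics and its relation with the energy
landscape: the surprising case of the spherical mixed $p$-spin model.
{\it Phys. Rev. X} {\bf 10} (2020), 031045.

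\bibitem{FZ} G. Folena, F. Zamponi.
On weak ergodicity breaking in mean-field spin glasses.
{\it SciPost Phys.} {\bf 15} (2023), 109.

\bibitem{FP} S. Franz, G. Parisi.
Recipes for metastable states in spin glasses.
{\it J. Physique I} {\bf 5} (1995), 1401--1415.

\bibitem{GZ} A. Guionnet, O. Zeitouni.
Concentration of the spectral measure for large matrices.
{\it Electron. Comm. Probab.} {\bf 5} (2000), 119--136.

\bibitem{HS1} B. Huang, M. Sellke.
Tight Lipschitz hardness for optimizing mean field spin glasses.
{\it Comm. Pure Appl. Math.} {\bf 78} (2025), 60--119.

\bibitem{HS2} B. Huang, M. Sellke.
Algorithmic threshold for multi-species spherical spin glasses.
arXiv:2303.12172.

\bibitem{HS3} B. Huang, M. Sellke.
Strong low degree hardness for stable local optima in spin glasses.
Preprint (2025).

\bibitem{JP} C. Jones, L. Pesenti.
Fourier analysis of iterative algorithms. arXiv:2404.07881.

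\bibitem{KD} J. Kent-Dobias.
Arrangement of nearby minima and saddles in the mixed spherical energy
landscapes. arXiv:2306.12779.

\bibitem{LCLR} J. Lang, V. Citro, L. Leuzzi, F. Ricci-Tersenghi.
Aging phase diagram and exact asymptotic energies of mixed spherical
spin glasses. arXiv:2608.20623.

\bibitem{Se} M. Sellke.
The threshold energy of low temperature Langevin dynamics for pure
spherical spin glasses.
{\it Comm. Pure Appl. Math.} {\bf 77} (2024), 4065--4099.

\bibitem{Su} E. Subag.
Following the ground states of full-RSB spherical spin glasses.
{\it Comm. Pure Appl. Math.} {\bf 74} (2021), 1021--1044.

\end{thebibliography}

\end{document}
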